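# Spin Superdiffusion in the Heisenberg Chain at Every Finite Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how spin spreads in the spin-1/2 Heisenberg chain in thermal equilibrium. For every temperature $0<T<\infty$ and either sign of the exchange, we prove that the second moment of the spin correlation function grows as $t^{4/3+o(1)}$. The dynamics is therefore neither diffusive nor ballistic, and the dynamical exponent is $3/2$. This extends to all temperatures a result recently proved at $T=\infty$. No hydrodynamic assumption or string hypothesis is used.

## I. Introduction

A magnet without long-range order is usually expected to transport spin by diffusion. For the infinite spin-1/2 chain in zero field,

$$H=J\sum_x \mathbf S_x\cdot\mathbf S_{x+1},\tag{1}$$

this expectation can be tested on the correlation function and its second moment,

$$G(x,t)=\mathrm{Re}\,\langle S^z_x(t)S^z_0\rangle,\qquad M(t)=\sum_x x^2\,[G(x,t)-G(x,0)].\tag{2}$$

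Diffusion gives $M\simeq2\chi Dt$, where $\chi=\sum_xG(x,0)$. A propagating mode gives $M\propto t^2$.

Narozhny [1] argued from bosonised perturbation theory that at finite temperature the chain (1) has propagating excitations and no diffusion. Later numerical work [2] and hydrodynamic theory [3] pointed to the intermediate law $M\sim t^{4/3}$, which is supported by neutron scattering on KCuF$_3$ [4]. Lower bounds on transport coefficients were obtained from quadratic charges [5].

At infinite temperature the exponent has now been proved. Takasan [6] showed that $M=t^{4/3+o(1)}$. He reports that Refs. [7,8] derived this law with its prefactor, and that Ref. [9] obtained the exponent independently. We know Refs. [7–9] only through his account. At $T=\infty$ the spins are statistically independent. We are not aware of a proof for a correlated Gibbs state, which is the setting of Ref. [1] and of the experiment.

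Here we give such a proof. Write $\hat G(q,t)=\sum_xe^{iqx}G(x,t)$.

**Theorem.** *Let $J\ne0$, $0<T<\infty$ and $\varepsilon>0$. For all sufficiently large $t$,*

$$t^{4/3-\varepsilon}\le M(t)\le t^{4/3+\varepsilon},\tag{3}$$

*and, uniformly in $q$,*

$$0\le\hat G(q,0)-\hat G(q,t)\le q^2t^{4/3+\varepsilon}.\tag{4}$$

Our plan follows Ref. [6]. There the current is split into a time derivative and a remainder, and the remainder is reduced by averaging over transfer matrices of several auxiliary spins. A related splitting appears in Refs. [7,8]. The use of the reduced current in a quadratic charge, and the inequality (23) below, also come from Ref. [6].

Finite temperature requires three further steps. First, we show that an auxiliary spin $s$ forgets its initial state at a rate of order $\chi/s^2$ per site. This is a thermal counterpart of the quasilocality found in Ref. [10]. Second, we prove the required decorrelation of currents using only clustering and symmetry. Third, we build the lower bound on the Yangian generator and show that its overlap with the current never vanishes.

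Section II collects the equilibrium facts, and Section III introduces the auxiliary spins. The upper bound is proved in Section IV and the lower bound in Section V. Section VI discusses the result. Two estimates are proved in the Appendices.

## II. Equilibrium State and Spin Current

We set $J=1$ and allow any real $\beta\ne0$. Since $G$ is even in $t$, negative $\beta$ covers the ferromagnet. Let $H_x=\mathbf S_x\cdot\mathbf S_{x+1}$, and let $H_I$ be the sum of the bonds inside an interval $I$. We write $G(r)=G(r,0)$, $\|A\|$ for the operator norm, and $\|A\|_2^2=\langle A^\dagger A\rangle$. When auxiliary spins are present, $\langle\cdot\rangle$ includes their normalised trace $\tau$. Constants $C$ may depend on $\beta$ and on integers that are held fixed.

We use two results of Araki [11].

**(i)** The equilibrium (KMS) state is unique. It is therefore the limit of the Gibbs states of growing intervals with any boundary terms, and it is invariant under translations, reflection, rotations and time reversal. If the support of $A$ ends a distance $r$ to the left of the support of $B$, then

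$$|\langle AB\rangle-\langle A\rangle\langle B\rangle|\le Ce^{-r/\xi}\|A\|\|B\|.\tag{5}$$

**(ii)** If $A$ acts on two neighbouring sites and $|u|\le|\beta|$, then $e^{-uH_I}Ae^{uH_I}$ has norm at most $C\|A\|$ and exponentially small tails, uniformly in $I$.

Let $V$ either cancel one bond or couple one site to an auxiliary system of any dimension, with $\|V\|\le1$. By (ii) and the Dyson series, $e^{-\beta(H_I+V)/2}e^{\beta H_I/2}$ and its inverse are uniformly bounded. This has the following consequence.

**(iii)** Adding $V$ changes the normalised density matrix by at most constant factors, from above and below, in the operator order.

In particular, cutting out two neighbouring sites gives

$$\|AB\|_2\le C\|A\|_2\|B\|\tag{6}$$

for any $B$ acting on these sites and on auxiliary spins.

The spin current is $\mathbf j_x=\mathbf S_x\times\mathbf S_{x+1}$, and $\dot{\mathbf S}_x=\mathbf j_{x-1}-\mathbf j_x$. A vector operator written in light type means its $z$ component. Every vector operator has zero mean. For an exponentially localised $A$ of zero mean, with translates $A_x$, define the Hilbert seminorms

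$$[\![A]\!]_q^2=\sum_xe^{iqx}\langle A^\dagger A_x\rangle,\qquad[\![A]\!]=[\![A]\!]_0 .$$

Time evolution preserves exponential localisation [12] and these seminorms. With $Q(t)=\int_0^tj_0(v)\,dv$, the continuity equation gives

$$\hat G(q,0)-\hat G(q,t)=(1-\cos q)\,[\![Q(t)]\!]_q^2,\qquad M(t)=[\![Q(t)]\!]^2.\tag{7}$$

We also need $\chi>0$. Suppose that $\chi=[\![S_0]\!]^2=0$, and let $\Sigma_n=\sum_{|x|\le n}S_x$. By the Schwarz inequality, $\langle\Sigma_nA\rangle$ and $\langle A\Sigma_n\rangle$ tend to zero for every exponentially localised $A$. The KMS condition and (ii) then give

$$\langle S_0^-\Sigma_nS_0^+\rangle=\langle\Sigma_nS_0^+\,e^{-\beta H}S_0^-e^{\beta H}\rangle\to0 .$$

But the left side equals $\langle S_0^-S_0^+\Sigma_n\rangle+\frac12$, which tends to $\frac12$. Hence $\chi>0$.

## III. Auxiliary Spins

Let $g$ be a large integer and $k=\lceil\ln^2g\rceil$. Auxiliary spins will have sizes between $g$ and a fixed power of $g$. A quantity is *negligible* if it is $O(g^{-n})$ for every $n$, as is $e^{-k/\xi}$. For operators, $A\approx B$ means that $\|A-B\|_2$ is negligible.

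For an auxiliary spin $\mathbf N$ of size $s$, put $\rho=s+\frac12$ and

$$K_x=\mathbf N\cdot\boldsymbol\sigma_x,\qquad L_x=\frac{K_x+\frac12}{\rho},\qquad L_x(\lambda)=L_x\cos\frac\lambda\rho-i\sin\frac\lambda\rho .$$

Since $K_x^2=s(s+1)-K_x$, the operator $L_x$ is Hermitian and unitary. A prime will denote $\partial_\lambda$ at $\lambda=0$.

A *stack* $\mathcal A$ is a list of auxiliary spins with $\sum1/s\le1$. Its $L_x(\lambda)$ is the ordered product of those of its members, and its $\mathbf N$ is their total spin. The *row* on $I=[x_1,x_2]$ is $U=L_{x_2}\cdots L_{x_1}$.

For one spin, $[H_x,K_{x+1}K_x]=\frac12(K_{x+1}-K_x)$. This gives the Sutherland relation [13],

$$[H_x,L_{x+1}L_x]=\tfrac i2\,(L_{x+1}L_x'-L_{x+1}'L_x),$$

which extends to stacks by the Leibniz rule. Summing over bonds, we obtain

$$(H_I+b_+)\,U=U\,(H_I+b_-),\qquad b_-=\tfrac i2L_{x_1}^\dagger L_{x_1}',\quad b_+=\tfrac i2L_{x_2}'L_{x_2}^\dagger .\tag{8}$$

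The operators $b_\pm$ are Hermitian, rotation invariant and of norm at most one. Cutting $I$ out of the chain and applying (iii) and (8) gives, for every $Z$,

$$\|U^\dagger ZU\|_2\le C\|Z\|_2,\tag{9}$$

with $C$ independent of the stack and of $I$.

The following loss of memory is proved in Appendix A.

**Lemma 1.** *For a single spin $s$, a row of $ks^2$ sites, and any operator $X$ on this spin with $\|X\|\le1$, we have $U^\dagger XU\approx\tau(U^\dagger XU)$.*

To extend it to a stack of $d$ spins, write $U=U_d\cdots U_1$ as a product of single-spin rows. Let $Z$ act on the stack and on sites $\ge x$. Conjugate $Z$ with the part of $U_d$ on those sites, and expand the result in the matrix units of spin $d$. The coefficients have norm at most $\|Z\|$ and do not act to the left of $x$. By Lemma 1, the next $ks^2$ sites remove the dependence on spin $d$, after which the rest of that row acts trivially.

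Repeat this for $U_{d-1},\dots,U_1$. By (9), the later conjugations together enlarge each error by only a constant factor. Thus, for every sufficiently long row,

$$\|U^\dagger ZU-Z^{\rm loc}\|_2\le\|Z\|\times\text{negligible}.\tag{10}$$

Here $Z^{\rm loc}$ acts only on chain sites $\ge x-k\sum_{\mathcal A}s^2$. The map $Z\mapsto Z^{\rm loc}$ contracts the operator norm and respects adjoints and rotations.

For chain operators $Z$ and stack operators $X$, define

$$\Lambda_{\mathcal A}Z=\tau(U^\dagger ZU),\qquad\Lambda^*_{\mathcal A}Z=\tau(UZU^\dagger),\qquad E_y(X)=\tau\big(U_{[x_1,y]}^\dagger XU_{[x_1,y]}\big).$$

Rows are long enough for (10) and, unless stated otherwise, of length polynomial in $g$. We replace these operators by their local versions when convenient, and always do so in sums over translations. Then $\Lambda$ extends supports only to the left, and its mirror image $\Lambda^*$ extends them only to the right. By (6), the replacement also changes time derivatives negligibly.

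We need three properties of these maps.

*Composition.* On a common row, joining stacks composes the maps, and the order does not matter. To see this, take two spins and let $R=\pm1$ alternate between successive values of their total spin. It commutes with $\mathbf N_1+\mathbf N_2$ and with $\mathbf N_1\cdot\mathbf N_2$. It reverses the sign of $\mathbf N_1\times\mathbf N_2=-i[\mathbf N_1\cdot\mathbf N_2,\mathbf N_1]$, which changes the total spin by exactly one. Conjugation by $R$ therefore exchanges the two factors of $L_x$, and $R$ drops out under $\tau$.

*Invariance of the state.* For local operators of polynomially bounded norm, up to negligible errors,

$$\langle(\Lambda Z_1)^\dagger\Lambda Z_2\rangle=\langle Z_1^\dagger Z_2\rangle,\qquad\langle Z_1^\dagger\Lambda Z_2\rangle=\langle(\Lambda^*Z_1)^\dagger Z_2\rangle.\tag{11}$$

Indeed, by (8), $U$ maps the Gibbs state of $H_I+b_-$ exactly to that of $H_I+b_+$. By (iii), Eq. (10) and its mirror image hold in these states, uniformly in $I$. Substitute the local versions and let $I$ grow to the whole chain. Both states converge to $\langle\cdot\rangle$ by (i).

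*Time derivatives.* Define linear maps $V_a,V_0$ on stack operators by

$$L_x(\lambda)^{-1}XL_x(\lambda)=X+(V_aX)\,\sigma_x^a+V_0X.\tag{12}$$

Repeated indices are summed, and $\lambda=0$ unless indicated. Then

$$\tfrac d{dt}\Lambda Z\approx\Lambda\dot Z,\qquad\Lambda j_y\approx j_y+\dot E_y(N),\tag{13}$$

$$\dot E_y(X)\approx-2E_{y-1}(V_aX)\,j_y^a+\tfrac12E_{y-1}(V_a'X)\,\sigma_y^a+\tfrac12E_{y-1}(V_0'X).\tag{14}$$

In each case the commutator with $H_{x_1-1}-b_-$ at the left end of the row is negligible, by (6) and (10). The first relation then follows from (8). For the second, take the commutator of $H_I+b_-$ with the conservation law

$$U^\dagger(N+S_{(y,x_2]})U=U_{[x_1,y]}^\dagger NU_{[x_1,y]}+S_{(y,x_2]},$$

where $S_I=\sum_{x\in I}S_x$. For (14), use $i[H_y,\sigma_y^a]=-2j_y^a$ and $L_y^\dagger\,i[b_+,X]L_y=\frac12(L_y^{-1}XL_y)'$.

## IV. Upper Bound on Spin Transport

We now show that the current is close to a time derivative.

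**Proposition.** *For every $\eta>0$ and all large $m$ there is a Hermitian vector operator $\mathbf w$, supported within distance $m^{2+\eta}$ of the origin, such that*

$$\|w\|\le m^{1+\eta},\qquad\sup_q[\![\bar j]\!]_q\le m^{-1+\eta},\qquad\text{where }\ \bar{\mathbf j}=\mathbf j_0+\dot{\mathbf w}.\tag{15}$$

To prove it, fix an integer $\nu$ and set

$$h=g^{2\nu},\qquad s_0=h,\qquad s_i=g^{\nu+2}s_{i-1}\quad(i=1,\dots,\nu).$$

Starting from $j^{(0)}=j_0$, average successively:

$$j^{(i)}=\frac1h\sum_{e=0}^{h-1}\Lambda_{s_i}^e\,j^{(i-1)} .$$

Thus $j^{(i)}$ is a convex combination of currents $\Lambda_{\mathcal A}j_0$. Their correlations obey the following estimate, proved in Appendix B.

**Lemma 2.** *Let $s=s_i$ and $k\le d<h$. Let $\mathcal A$ and $\mathcal B$ consist of fewer than $h$ spins of each of the sizes $s_1,\dots,s_{i-1}$, and put $O=\Lambda_{\mathcal B}^*\Lambda_{\mathcal A}j_0$. For large $g$,*

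$$\sum_y|\langle O\,\Lambda_s^dj_y\rangle|\le h^{10}/s^2.\tag{16}$$

Let $\mu_i=\sup_q[\![j^{(i)}]\!]_q^2$, and expand the square as a sum over pairs $e,e'$. At most a fraction $2k/h$ of the pairs have $|e-e'|<k$. By (11) and the Schwarz inequality, each of these contributes at most $\mu_{i-1}$, up to a negligible error. For the other pairs, (11) and the commutativity of the maps reduce the contribution to (16). Hence

$$\mu_i\le\frac{2k}h\,\mu_{i-1}+\frac{2h^{10}}{s_i^2}.$$

Since $s_i^2=hg^4s_{i-1}^2$, this gives $s_i^2\mu_i\le g^5s_{i-1}^2\mu_{i-1}+2h^{10}$. Now $g^{5\nu}=h^{5/2}$ and $s_0^2\mu_0\le Ch^2$, so $s_\nu^2\mu_\nu\le h^{13}$.

Put $m=s_\nu$, so that $h=m^{2/(\nu+4)}$. By (13), $j^{(\nu)}\approx j_0+\dot w$, where $\mathbf w$ is the corresponding convex combination of the local operators $E_0(\mathbf N)$. Its norm is at most $2hm$ and its range is at most $2hkm^2$. Choosing $\nu>14/\eta$ gives (15) with room to spare. Successive values of $m=g^{\nu(\nu+4)}$ have ratio tending to one, so the Proposition holds for all large $m$.

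By (5) and (15), $[\![w]\!]_q\le m^{2+2\eta}$. Integrating $j_0=\bar j-\dot w$ gives

$$[\![Q(v)]\!]_q\le2m^{2+2\eta}+v\,m^{-1+\eta}\le3m^{2+2\eta}\qquad(0\le v\le m^3).\tag{17}$$

With $m=t^{1/3}$ and $\eta$ small, Eqs. (7) and (17) prove (4) and the upper bound in (3).

## V. Absence of Diffusion

For the lower bound we construct a slowly varying operator that overlaps with the current. Let $m=t^{1/3}$ and $R=m^{2+8\eta}$. In this Section $k$ and negligibility are defined with $m$ in place of $g$.

We start from the Yangian generator $\sum_{x<y}\mathbf S_x\times\mathbf S_y$ [14] and cut it off at distance $R$. Let $f(r)=F(r/R)$, where $F$ is a fixed smooth function equal to one on $[0,1]$ and to zero on $[2,\infty)$. Put $\varphi(r)=f(r)-f(r-1)$ and

$$\mathbf Y=\sum_{r\ge1}f(r)\,\mathbf S_0\times\mathbf S_r .$$

We write $\doteq$ for equality up to differences of translates, which have $[\![\cdot]\!]=0$. A bond acting on its own pair gives $i[H_x,\mathbf j_x]=\frac12(\mathbf S_x-\mathbf S_{x+1})\doteq0$. The other terms follow from the continuity equation, and

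$$\dot{\mathbf Y}\doteq\sum_r\varphi(r)\,[\mathbf S_0\times\mathbf j_{r-1}-\mathbf j_0\times\mathbf S_r].$$

Only widely separated factors remain, so we can bring in the reduced current. Put $\bar{\mathbf S}_x=\mathbf S_x+\mathbf w_{x-1}-\mathbf w_x$, whose time derivative is $\bar{\mathbf j}_{x-1}-\bar{\mathbf j}_x$, and define

$$\mathbf B=\mathbf Y+\sum_r\varphi(r)\,[\mathbf S_0\times\mathbf w_{r-1}-\mathbf w_0\times\bar{\mathbf S}_r].\tag{18}$$

On differentiating, the bare current survives only in $\mathbf j_{-1}\times\mathbf w_{r-1}-\mathbf j_0\times\mathbf w_r\doteq0$. Therefore

$$\dot{\mathbf B}\doteq\sum_r\varphi(r)\,[\bar{\mathbf S}_0\times\bar{\mathbf j}_{r-1}-\bar{\mathbf j}_0\times\bar{\mathbf S}_r].\tag{19}$$

Let $A,\tilde A$ have zero mean, polynomially bounded norm, and range much smaller than $R$. By (5), up to a negligible error,

$$\Big[\!\Big[\sum_r\varphi(r)A_0\tilde A_r\Big]\!\Big]^2=\int_{-\pi}^{\pi}\frac{dq}{2\pi}\,|\hat\varphi(q)|^2\,[\![A]\!]_{-q}^2\,[\![\tilde A]\!]_q^2 .$$

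We have $\sum\varphi(r)^2\le C/R$ and $\sum[\varphi(r+1)-\varphi(r)]^2\le C/R^3$, while $[\![\bar S]\!]_q\le C+|q|\,m^{2+2\eta}$. Also, a four-spin correlator is negligible if one spin is farther than $k$ from all the others. Counting the remaining terms gives $[\![Y]\!]\le Ck\sqrt R$. Together with (15), these estimates yield

$$[\![B]\!]\le Ck\sqrt R,\qquad[\![\dot B]\!]\le Cm^{-1+\eta}/\sqrt R.\tag{20}$$

The overlap is most easily found in the Kubo–Mori product [15]. For Hermitian operators,

$$(A,B)=\frac2{\pi|\beta|}\int dv\,\ln\coth\frac{\pi|v|}{2|\beta|}\;\mathrm{Re}\,\langle A(v)B\rangle .$$

This product is positive definite and satisfies $(\dot A,B)=-(i/\beta)\langle[A,B]\rangle$. Its kernel is a probability density, so $(\!(A,B)\!)=\sum_x(A_x,B)$ is bounded in modulus by $[\![A]\!][\![B]\!]$.

Write $j_x=j_{x+n}+\dot S_{(x,x+n]}$ and let $n\to\infty$. For local $B$ this gives

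$$(j_x,B)=-\frac i\beta\sum_{y>x}\langle[S^z_y,B]\rangle.\tag{21}$$

For $B=(\mathbf S_0\times\mathbf S_r)^z$, the right side is $-2G(r)/\beta$ when $0\le x<r$, and zero otherwise. The terms added in (18) contribute negligibly, because the commutator leaves one of two distant factors of zero mean untouched. Hence, as $m\to\infty$,

$$(\!(j,B)\!)\to-\frac{2\gamma}\beta,\qquad\gamma=\sum_{r\ge1}r\,G(r).\tag{22}$$

It remains to show that $\gamma\ne0$. Equation (21) gives $0<(j_0,j_0)=-2G(1)/\beta$, so $G(1)\ne0$. For the ferromagnet every $G(r)$ is non-negative [16], and thus $\gamma>0$.

For the antiferromagnet, reflection positivity [17] states that the matrix $-G(x+y-1)$, with $x,y\ge1$, is positive semidefinite. The sum of its entries is $-\gamma$. If this sum were zero, the Schwarz inequality would force every row sum $\sum_{r\ge x}G(r)$ to vanish. Subtracting the first two rows would give $G(1)=0$, a contradiction.

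Finally, integrate the derivative of $(\!(Q(v),B(v))\!)$ from $0$ to $t$. Since $(\!(j(v),B(v))\!)$ is constant, we obtain

$$t\,|(\!(j,B)\!)|\le[\![Q(t)]\!]\,[\![B]\!]+[\![\dot B]\!]\int_0^t[\![Q(v)]\!]\,dv.\tag{23}$$

By (17) and (20), the last term is at most $Ct\,m^{-\eta}$. It is therefore small compared with the left side, and

$$\sqrt{M(t)}\ge\frac{t}{Ck\sqrt R}\ge m^{2-5\eta}$$

for large $t$. Since $\eta$ is arbitrary, this completes the proof of the Theorem.

## VI. Conclusions

At every finite temperature, the Green–Kubo coefficient $M(t)/2\chi t$ of the Heisenberg chain diverges as $t^{1/3+o(1)}$. This establishes the absence of diffusion asserted in Ref. [1] and gives the rate of the divergence.

The propagating behaviour proposed there does not persist at long times. The spin Drude weight, which is proportional to $\lim M(t)/t^2$, vanishes. By (4), $\hat G(q,t)-\hat G(q,0)$ tends to zero on the ballistic scale $t\propto1/q$ as $q\to0$.

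Apart from integrability, the proof uses the general equilibrium properties (i) and (ii) and two non-vanishing static quantities, $\chi$ and $\gamma$. The first controls the loss of memory of the auxiliary spins. The second couples the current to the Yangian generator.

We have not determined the amplitude of $M(t)$ or the scaling function of $G(x,t)$. The time after which (3) holds is not claimed to be uniform as $T\to0$. The spin-phonon coupling also considered in Ref. [1] breaks integrability and is not treated here.

## Appendix A

Here we prove Lemma 1. The idea is to factorise the part of $U^\dagger XU$ that still acts on the auxiliary spin. One factor is bounded in operator norm, and the other decays in the Gibbs state.

*Factorisation.* We use an explicit form of the fusion relation [18]. In terms of Schwinger bosons $c_1,c_2$, the site matrix elements of $K$ are $K_{\alpha\beta}=c_\beta^\dagger c_\alpha-s\delta_{\alpha\beta}$. Let $K^\pm$ be the same operator for spin $s\pm\frac12$, and define

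$$\mathcal D(X)=c_1Xc_2-c_2Xc_1 ,$$

which maps spin $s+\frac12$ to spin $s-\frac12$. The boson algebra gives

$$c_\gamma(K+\tfrac12)_{\alpha\mu}=K^-_{\alpha\mu}c_\gamma+\delta_{\gamma\mu}c_\alpha,\qquad(K+\tfrac12)_{\mu\beta}c_\delta=c_\delta K^+_{\mu\beta}+\delta_{\mu\beta}c_\delta-\delta_{\delta\beta}c_\mu .$$

Insert these into $\rho^2\mathcal D(LXL)$. Besides $K^-\mathcal D(X)K^+$ there are three terms proportional to $c_\alpha X\epsilon_{\delta\beta}c_\delta$. Their coefficients are $\frac12-s$, $s+\frac32$ and $-2$, which sum to zero. On a row of $r$ sites, therefore,

$$\mathcal D(U^\dagger XU)=\rho^{-2r}\,(W^-_r)^\dagger\,\mathcal D(X)\,W_r^+,\qquad W_r^\pm=K_r^\pm\cdots K_1^\pm.\tag{A1}$$

In the Hilbert–Schmidt norm, the same algebra gives

$$\|\mathcal D(X)\|_{\rm HS}^2=\sum_a\|[N^a,X]\|_{\rm HS}^2\ge2\|X-\tau(X)\|_{\rm HS}^2 .$$

It is therefore enough to show that (A1) is negligible in the Gibbs state.

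*Operator bound.* For any auxiliary spin, put $\kappa^2=\rho^2+\frac14$ and $W(v)=(v+K_r)\cdots(v+K_1)$. On the line $v=\frac12+i\lambda$, each factor has norm $(\rho^2+\lambda^2)^{1/2}$. The same holds on $v=-\frac12+i\lambda$ after transposing the auxiliary indices, because transposition takes $\mathbf N$ to a unitary conjugate of $-\mathbf N$.

On both lines $\rho^2+\lambda^2\le|\kappa^2-v^2|$. Apply the maximum principle in the strip to each auxiliary matrix element of $W(v)(\kappa^2-v^2)^{-r/2}$. At $v=0$ it gives

$$\|W_r\|\le(2s+1)\,\kappa^r.\tag{A2}$$

For the two spins in (A1), $\kappa_-^2\kappa_+^2=\rho^4+\frac14$. Thus $(\kappa_-\kappa_+/\rho^2)^r$ is bounded for $r=ks^2$. It remains to prove that $\kappa_+^{-r}\|W_r^+\|_2$ is negligible.

*Thermal decay.* Drop the index $+$. Let $F_x(X)=\kappa^{-2x}W_x^\dagger XW_x$ and $f(x)=\langle F_x(1)\rangle$. By (A2), $\|F_x(X)\|\le Cs^2\|X\|$. Also, $|\langle F_x(X)\,o\rangle|\le\|X\|\|o\|f(x)$ if $o$ acts to the right of $x$. Write

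$$\kappa^{-2}KXK=X+(\mathcal W_aX)\sigma^a+\mathcal W_0X .$$

On polynomials in $\mathbf N/\rho$ of bounded degree, each $\mathcal W_\mu$ gains a factor $1/s$. Direct calculation gives

$$\mathcal W_01=-\frac1{2\kappa^2},\qquad\mathcal W_a1=-\frac{N^a}{\kappa^2},\qquad\mathcal W_aN^a=\frac{s(s+1)}{\kappa^2},\qquad\mathcal W_0N^a=-\frac{3N^a}{2\kappa^2}.$$

In particular, $f$ changes by a factor $1+O(k/s)$ over $2k$ sites, and

$$f(x+1)=f(x)-\kappa^{-2}\big[\tfrac12f(x)+\langle F_x(N^a)\sigma^a_{x+1}\rangle\big].$$

For $x\ge2k$, expand over the last $k$ sites:

$$F_x(N^a)=F_{x-k}(N^a)+\sum_{z=x-k+1}^x\big[F_{z-1}(\mathcal W_bN^a)\sigma_z^b+F_{z-1}(\mathcal W_0N^a)\big].$$

The first term has negligible correlation with $\sigma^a_{x+1}$, by (5). The $\mathcal W_0$ terms contribute $O(k/s)f(x)$. In the other terms we replace $F_{z-1}$ by $F_{x-2k}$, at a total cost $O(k^2/s)f(x)$, and factorise by (5).

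Since $\langle\sigma^b_z\sigma^a_{x+1}\rangle=4\delta_{ab}G(x+1-z)$ and $\frac12+4\sum_{r\ge1}G(r)=2\chi$, the result is

$$f(x+1)=\Big(1-\frac{2\chi+o(1)}{s^2}\Big)f(x)+\text{negligible},$$

uniformly in $x$. Because $\chi>0$, $f$ is negligible after $ks^2$ steps. This proves Lemma 1.

## Appendix B

Here we prove Lemma 2. Put $\ell=s^2/g^2$ and $n_0=2hks^2$. By (10) and (13), the operator $O$ is supported in $[-\ell,\ell]$ and $\|O\|\le1$. Moreover, $O\approx j_0+\dot w$, where $w$ is Hermitian, has support in the same interval, and obeys $\|w\|\le hs$.

By (5), the terms of (16) with $y<-2\ell$ or $y>n_0$ have a negligible sum. Two ranges remain.

### 1. The range $|y|\le2\ell$

Over this distance an auxiliary spin hardly moves. We show that it acts on vectors as an averaged rotation by $\pi$, that is, as multiplication by $-1/3$.

By a *polynomial* of degree $p$ we mean a combination of products of at most $p$ Pauli matrices on distinct sites of $[-3\ell,3\ell]$. Give a product of $n$ matrices the weight $\ell^{n/2}$, and let $|Z|$ be the largest weighted coefficient of $Z$ in modulus.

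A correlator of $2n$ spins is negligible if one of them is farther than $k$ from all the others. There are at most $C(k\ell)^n$ other configurations. Hence

$$\|Z\|_2\le Ck^p|Z|.\tag{B1}$$

Define $\pi(Z)=\sup|\langle AZ\rangle|$, taken over local $A$ supported in $[-2\ell,\infty)$ with $\|A\|\le1$. The map $\Lambda^*$ preserves this set of operators. By (11), powers of $\Lambda=\Lambda_s$ therefore increase $\pi$ at most negligibly.

*Claim.* Fix an integer $b$. Let $Z$ be a component of a vector polynomial of bounded degree $p$, supported within distance $Ck$ of $[-2\ell,2\ell]$. Then there is another such polynomial $Z_1$, with larger but still bounded degree and $C$, for which

$$|Z_1|\le\frac Cg|Z|,\qquad\pi\big((\Lambda+\tfrac13)Z-Z_1\big)\le Cg^{-b}|Z|.\tag{B2}$$

To prove this, conjugate each Pauli product with the $L_x$, moving from right to left. The auxiliary operator $X$ starts as $1$ and is a polynomial in $\mathbf n=\mathbf N/\rho$. At an empty site and at an occupied site we have, respectively,

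$$LXL=X+(V_aX)\sigma^a+V_0X,\qquad LX\sigma^aL=X\,\Omega^{ac}\sigma^c+O(1/s).$$

Here $\Omega^{ac}=2n^an^c-\delta^{ac}$, $V_aX=O(1/s)$, and $V_0X=-\frac12[n^a,[n^a,X]]=O(1/s^2)$. Each $O(\cdot)$ term is the stated power of $s$ times a bounded polynomial. We call the first term of each formula *rigid* and the others *corrections*.

Each correction reduces the norm $|\cdot|$ by a factor $C/g$. There are four kinds:

- Creating a Pauli matrix costs $1/s$ and raises the weight by $\sqrt\ell$. The net factor is $\sqrt\ell/s=1/g$.
- Removing one costs $1/s$, lowers the weight by $\sqrt\ell$, and can happen at $C\ell$ sites. The net factor is $C/g$.
- Changing one costs $1/s$.
- Applying $V_0$ costs $1/s^2$ and can happen at $C\ell$ sites.

The auxiliary operator depends only on the sequence of labels and corrections, and not on their positions.

Stop expanding a term at its $c$-th correction, where $c$ is a fixed integer. Also stop if, to the left of both $-2\ell$ and the support of $Z$, there have been $k$ consecutive sites without a correction.

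In a term stopped by the first rule, the unexpanded part is bounded in operator norm and acts to the left of the expanded part. Apply (B1) to the expanded part, and sum over the initial products and the stopping site. These terms have total norm at most $C\ell^{p+1}k^{p+c}g^{-c}|Z|$. This is below $g^{-b}|Z|$ when $c$ is large enough.

In a term stopped by the second rule, the unexpanded part $E_x(X)$ is separated by $k$ sites from the rest and from the test operator $A$. By (5) it can be replaced by its mean, which equals $\tau(X)$ by rotation invariance.

The trace of a polynomial in $\mathbf n$ is its average over the unit sphere, up to $O(1/s)$. In the purely rigid term, all spins are rotated by the same $\Omega$. Since $Z$ is a vector and the average of $\Omega$ is $-1/3$, this term gives $-Z/3$. The remaining terms form $Z_1$. Every step respects rotations, so $Z_1$ is again a vector. This proves the Claim.

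Apply (B2) $b$ times, starting from $j_y$, for which $|j_y|\le\ell$. With (B1), this gives

$$\pi\big((\Lambda+\tfrac13)^bj_y\big)\le C\ell k^Cg^{-b}.$$

The bounded sequence $u_d=\langle O\Lambda^dj_y\rangle$ therefore satisfies a linear recursion with characteristic polynomial $(z+\frac13)^b$, up to an error of this size. The recursion is stable, so

$$|u_d|\le C\big(\ell k^Cg^{-b}+d^b3^{-d}\big).$$

Since $b$ is arbitrary and $d\ge k$, the whole range contributes negligibly to (16).

### 2. The range $2\ell<y\le n_0$

Now $E_x$ and $V_\mu$ refer to the stack of $d$ spins $s$. Put $\theta=h/s$. Let $|X|_n$ be the largest norm of a nested commutator of $X$ with at most $n$ of the generators $N_i^a$, the norm of $X$ itself included. We first show that

$$\begin{aligned}|V_aX|_n&\le C\theta\,|X|_{n+2},\\ |V_0X|_n+|V_a'X|_n&\le C\theta^2|X|_{n+2},\\ |V_0'X|_n&\le C\theta^3|X|_{n+2}.\end{aligned}\tag{B3}$$

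Allow complex $|\lambda|\le\rho/h$. Let $L_{(i)}$ be the factor of spin $i$, and let $L_{<i}$ be the product of the earlier factors. These products and their inverses have bounded norms $|\cdot|_n$, since each commutator affects only one factor. We have

$$L^{-1}XL-X=\sum_iL_{<i}^{-1}\,L_{(i)}^{-1}[X,L_{(i)}]\,L_{<i}.$$

Each summand is $O(1/s)$, which gives the bound on $V_a$.

To obtain $V_0$, take the normalised trace over the site. The trace is cyclic up to commutators with the entries of $L_{<i}^{-1}$, and such a commutator gains a factor $\theta$. The term that remains after cycling is $-\frac12\cos^2(\lambda/\rho)\,[n_i^a,[n_i^a,X]]=O(1/s^2)$. This gives the bound on $V_0$. Cauchy's estimate in $\lambda$ gives the bounds on $V_a'$ and $V_0'$.

Now expand the right side of (14) towards the left, using

$$E_z(X)=E_{z-1}(X)+E_{z-1}(V_aX)\sigma_z^a+E_{z-1}(V_0X).$$

The last two terms are the corrections. Stop at the fourth correction, or after $k$ consecutive sites without one. This produces at most $Ck^4$ terms, and those stopped by the first rule are of order $\theta^5$.

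Pair the expansion of $\dot E_x(X)$ with a Hermitian operator $A$ supported to the left of $x-5k$. In a term stopped by the second rule, (5) lets us replace the Pauli matrices by their joint mean. The terms of order $\theta$ and $\theta^2$ then vanish, since their means are $\langle j_x^a\rangle$, $\langle\sigma_x^a\rangle$ and $\langle\sigma_z^bj_x^a\rangle$ with $z<x$. The last of these is zero by time reversal. Therefore, up to a negligible error,

$$\langle A\dot E_x(X)\rangle=\sum_{x-5k\le z<x}\langle AE_z(X_z)\rangle+O\big(k^4\theta^5|X|_{10}\|A\|_2\big),\qquad\sum_z|X_z|_n\le Ck^4\theta^3|X|_{n+10}.\tag{B4}$$

We use (B4) twice. By (13), $\Lambda_s^dj_y\approx j_y+\dot E_y(N)$, and $\langle Oj_y\rangle$ is negligible. Since $|N|_n\le Chs$, Eq. (B4) with $A=O$ reduces $\langle O\Lambda_s^dj_y\rangle$ to a sum of terms $\langle OE_z(X_z)\rangle$.

Next we move the current in $O$ out of reach by means of the continuity equation:

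$$O\approx j_{-n_0}+\dot w_1,\qquad w_1=w-S_{(-n_0,0]},\qquad\|w_1\|_2\le hs+C\sqrt{n_0}\le2hs.$$

The current $j_{-n_0}$ is far from the support of $E_z(X_z)$ and contributes negligibly. By stationarity,

$$\langle\dot w_1E_z(X_z)\rangle=-\langle w_1\dot E_z(X_z)\rangle ,$$

and (B4) applies again with $A=w_1$. Altogether,

$$|\langle O\Lambda_s^dj_y\rangle|\le Ck^8\theta^6(hs)^2+Ck^4\theta^5hs\le Ck^8h^8/s^4 .$$

There are at most $n_0=2hks^2$ such terms. Their sum is at most $Ck^9h^9/s^2$, which proves (16) for large $g$.
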